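\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Clm}[Thm]{Claim}
\newtheorem*{Ma}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Asu}[Thm]{Assumption}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[A Dimension-Free Sphere Theorem]{A Dimension-Free Sphere Theorem for the Volume and the Eigenvalues of the Laplacian}
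\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pinching constants in the volume and eigenvalue sphere theorems under positive Ricci curvature can be chosen independently of the dimension. The same holds for the volume growth condition which forces a manifold with non-negative Ricci curvature to be diffeomorphic to the Euclidean space.
\end{abstract}

\subjclass[2020]{53C20; 58J50; 58J35}
\maketitle

\section{Introduction}

The purpose of this article is to prove that a closed $n$-dimensional manifold with $\Ric\geq(n-1)g$ is diffeomorphic to the sphere if its volume, or the mean of its first $n+1$ eigenvalues, is close to that of the unit sphere, with one pinching constant for all $n$ (see the Main Theorem below). We start with the results that lead to this question.

All manifolds are connected and have no boundary. We write $S^n$ for the unit sphere, $\omega_n$ for the volume of the unit ball of $\R^n$, and $\lambda_k$ for the $k$-th positive eigenvalue of $-\Delta$. If $\Ric\geq(n-1)g$, then $\Vol(M)\leq\Vol(S^n)$ by Bishop's theorem and $\lambda_1\geq n$ by Lichnerowicz's theorem. Almost maximal volume determines the manifold.

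\begin{Thm}[\cite{CC1,Per}]\label{CC}
For each $n\geq2$ there is $\delta(n)>0$ with the following properties.
\begin{itemize}
\item[(i)] A closed $n$-manifold with $\Ric\geq(n-1)g$ and $\Vol(M)\geq(1-\delta(n))\Vol(S^n)$ is diffeomorphic to $S^n$.
\item[(ii)] A complete $n$-manifold with $\Ric\geq0$ and $\Vol(B_r(x))\geq(1-\delta(n))\omega_nr^n$ for all $r>0$ is diffeomorphic to $\R^n$.
\end{itemize}
\end{Thm}

Perelman obtained a homeomorphism in (i) and contractibility in (ii). The form above is due to Cheeger and Colding. There is a spectral counterpart.

\begin{Thm}[\cite{Au,Ho,Pet}]\label{PAH}
For each $n\geq2$ there is $\delta(n)>0$ such that a closed $n$-manifold with $\Ric\geq(n-1)g$ and $\lambda_n\leq n+\delta(n)$ is diffeomorphic to $S^n$.
\end{Thm}

Petersen assumed a bound on $\lambda_{n+1}$, and Aubry and Honda lowered the index. Wang and Zhao \cite{WZ} showed that, for small $\delta(n)$, the first $n+1$ eigenfunctions provide a diffeomorphism. Aino found a version for products.

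\begin{Thm}[\cite{Ai}]
For $n\geq5$ and $2\leq p<n/2$ there is $\delta=\delta(n,p)>0$ with the following property. Suppose that a closed $n$-manifold satisfies $\Ric\geq(n-p-1)g$,
\[
\lambda_{n-p+1}\leq n-p+\delta,\qquad \lambda_{n+1}\leq\frac{p(n-p-1)}{p-1}+\delta,
\]
and carries a $p$-form $\omega\neq0$ with $\|\nabla\omega\|_{L^2}^2\leq\delta\|\omega\|_{L^2}^2$. Then it is diffeomorphic to $S^{n-p}\times S^p$.
\end{Thm}

The proofs of these theorems go through Gromov--Hausdorff approximation in a fixed dimension, and they leave open how small $\delta(n)$ has to be. Munn \cite{Mu} made Perelman's argument for the homotopy groups explicit, with constants that depend on $n$. Open problems on gap constants of this kind are collected in \cite{HM}. Li, Miao and Zhang \cite{LMZ} recently pointed out that even a rough lower bound for $\delta(n)$ in Theorem~\ref{CC}(i) is missing when $n\geq4$. We show that $\delta(n)$ is bounded away from zero.

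\begin{Ma}
There is a constant $\delta>0$, independent of $n$, with the following property. Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq2$ with $\Ric\geq(n-1)g$. If
\[
\Vol(M)\geq(1-\delta)\Vol(S^n)\qquad\text{or}\qquad \frac1{n+1}\sum_{k=1}^{n+1}\lambda_k\leq n+\delta,
\]
then $M$ is diffeomorphic to $S^n$.
\end{Ma}

\begin{Thm}\label{open}
There is a constant $\delta>0$, independent of $n$, such that every complete Riemannian manifold of dimension $n\geq2$ with $\Ric\geq0$ and $\Vol(B_r(x))\geq(1-\delta)\omega_nr^n$ for all $r>0$ is diffeomorphic to $\R^n$.
\end{Thm}

Products of spheres show that the Main Theorem has the optimal order in $n$. For $n=2p$, the metric on $S^p\times S^p$ with $\Ric=(n-1)g$ has $\lambda_1=\cdots=\lambda_{n+2}=n+1+2/(n-2)$, and its volume divided by $\Vol(S^n)$ tends to $\sqrt{2/{\rm e}}$. Our $\delta$ can be computed from the proof, but we have not evaluated it. We do not know whether $n$ eigenvalues suffice, as they do in Theorem~\ref{PAH}.

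Our argument has some resemblance to Section 3 of \cite{Ai}. There the eigenfunctions serve as coordinates on a sphere, and the measure is moved by flows whose symmetrized derivative is under control. The dimension of the spherical factor is then removed from the Bochner inequality, by inserting a function whose Hessian is almost a multiple of the metric. All this takes place on a Gromov--Hausdorff limit, which is not available when the dimension varies. We work instead on the cone over $M$, insert the logarithm of the heat kernel, and remove the whole dimension. The remaining terms are bounded by $\log(\Vol(S^n)/\Vol(M))$ with numerical constants. The gradient of the same function transports the heat kernel measures.

Several tools come from elsewhere. The heat kernel identities in Section~\ref{sB} go back to Li--Yau \cite{LY}, Perelman \cite{Per2}, Ni \cite{Ni} and Bamler \cite{Ba}. The bound on quadratic forms in Lemma~\ref{hess} uses a device of Hsu, Kakade and Zhang \cite{HKZ}. The frequency in Section~\ref{sU} is a variant of Poon's \cite{Po}. The plan of excluding critical points by following a function through all scales is that of Cheeger, Jiang and Naber \cite{CJN}, whose constants depend on the dimension. The new steps are Propositions~\ref{down} and~\ref{up}, which change the scale with no dimensional loss, and Theorem~\ref{eig}, which bounds the volume by the eigenvalues.

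\section{Preliminaries}

\subsection{Basic notation}

The norm $|\cdot|$ of a tensor or a matrix is the Hilbert--Schmidt norm, and $\|\cdot\|_{\rm op}$ is the operator norm. The letter $C$ always denotes a numerical constant. It may change from line to line, but it depends neither on the dimension, nor on the space, nor on the parameter $L$ below. Constants called $c$ may depend on the space.

We treat two situations together.

\begin{Asu}\label{asu}
The space $X$ is one of the following.
\begin{itemize}
\item[(a)] $X$ is the metric cone, with vertex $o$, over a closed manifold $(M,g_M)$ of dimension $n\geq2$ with $\Ric\geq(n-1)g_M$. We put $m:=n+1$, $X_*:=X\setminus\{o\}$, $g:={\rm d}r^2+r^2g_M$ and $\theta:=\Vol(M)/\Vol(S^n)$.
\item[(b)] $(X,g)$ is a complete manifold of dimension $m\geq2$ with $\Ric\geq0$ and
$\theta:=\lim_{r\to\infty}\Vol(B_r(x))/(\omega_mr^m)>0$. We put $X_*:=X$.
\end{itemize}
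In both cases we put $\ell:=-\log\theta\geq0$.
\end{Asu}

We have $\Ric\geq0$ on $X_*$, and $X$ with its volume measure is an ${\rm RCD}(0,m)$ space (see \cite{Ke} for the cone). Every ball of radius $r$ has volume between $\theta\omega_mr^m$ and $\omega_mr^m$. Rescaling the metric preserves Assumption~\ref{asu} and the number $\ell$.

\subsection{The heat flow and some properties}

Let $H(x,y,t)$ be the heat kernel of $X$. We write
\[
\nu_{x,t}:=H(x,y,t)\dd y,\qquad P_t\phi(x):=\int\phi\dd\nu_{x,t},\qquad \Box:=\partial_t-\Delta.
\]
The kernel is continuous, and it is smooth on $X_*\times X_*\times(0,\infty)$. In case (a) we have $H(\rho x,\rho y,\rho^2t)=\rho^{-m}H(x,y,t)$ and $H(o,y,t)=\theta^{-1}(4\pi t)^{-m/2}{\rm e}^{-r(y)^2/4t}$. We use the following known facts.

\begin{itemize}
\item \emph{Gaussian bounds.} For $a\in(0,1)$ and $j\geq0$ there is $c=c(m,\theta,a,j)$ such that, with $d=d(x,y)$,
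\begin{equation}\label{gauss}
\begin{gathered}
H\geq c^{-1}t^{-m/2}{\rm e}^{-d^2/((4-a)t)},\\
|\partial_t^jH|+\sqrt t\,|\nabla\partial_t^jH|\leq c\,t^{-m/2-j}{\rm e}^{-d^2/((4+a)t)}.
\end{gathered}
\end{equation}
See \cite{JLZ} for $j=0$. The case $j>0$ follows from \cite[Theorem 4]{Da} and the semigroup property.

\item \emph{Functional inequalities.} We have $|\nabla P_t\phi|\leq P_t|\nabla\phi|$ by \cite{Sa}. The usual interpolation along the heat flow \cite{BGL} turns this into
\begin{gather}
2t|\nabla P_t\phi|^2(x)\leq\Var_{\nu_{x,t}}(\phi)\leq2tP_t|\nabla\phi|^2(x),\label{poin}\\
t\frac{|\nabla P_t\phi|^2}{P_t\phi}(x)\leq\Ent_{\nu_{x,t}}(\phi)\leq tP_t\frac{|\nabla\phi|^2}{\phi}(x)\qquad(\phi>0),\label{lsi}
\end{gather}
where $\Ent_\nu(\phi):=\int\phi\log\phi\dd\nu-\int\phi\dd\nu\,\log\int\phi\dd\nu$.

\item \emph{The Li--Yau inequality} \cite{Ji,LY}. We have $\Delta\log H\geq-m/(2t)$ in either variable.

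\item \emph{Brownian motion.} The diffusion $(\mathsf X_t)$ on $X_*$ with generator $\Delta$ lives forever and has transition density $H$. In case (a) this holds because its radial part is a Bessel process of dimension $m\geq3$. The supremum of $d(\mathsf X_0,\mathsf X_t)$ over a bounded time interval has finite moments of all orders.
\end{itemize}

The bounds \eqref{gauss} depend on $m$, and they never enter the value of $\delta$. They show that $\partial_t^jH/H$ and $\nabla\partial_t^jH/H$ are $O({\rm e}^{bd^2})$ for every $b>0$, locally uniformly in $t$. By interior estimates, the same holds for all derivatives in a variable that stays in a compact subset of $X_*$. This justifies the differentiations under the integral sign below. We integrate by parts only in the form $\int\Div W=0$, where $W$ is a smooth vector field on $X_*$ which is bounded near the vertex, has Gaussian decay, and has integrable divergence.

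\begin{Lem}\label{duh}
Let $w$ be smooth on $X_*\times[t_1,t_2]$, and take $x\in X_*$. If $w\geq0$ and $\Box w\geq0$, then
\[
w(x,t_2)\geq P_{t_2-t_1}[w(\cdot,t_1)](x)+\int_{t_1}^{t_2}P_{t_2-t}[\Box w(\cdot,t)](x)\dd t.
\]
If $\Box w$ does not change sign and $|w|\leq c(1+d(x,\cdot))^k$ for some $k$, then the two sides are equal, whatever the sign of $w$.
\end{Lem}

\begin{proof}
Apply It\^o's formula to $w(\mathsf X_\tau,t_2-\tau)$, stopped at the exit from a compact subset of $X_*$, and exhaust $X_*$. The integral of $\Box w$ converges monotonically. The terminal value is handled by Fatou's lemma in the first case and by dominated convergence in the second.
\end{proof}

The Nash entropy is
\[
N(x,t):=-\int H(x,y,t)\log H(x,y,t)\dd y-\frac m2\log(4\pi{\rm e}t).
\]
It is continuous on $X\times(0,\infty)$ and smooth on $X_*\times(0,\infty)$.

\begin{Lem}\label{nash}
We have $-\ell\leq N\leq0$, and $N(\cdot,t)\to0$ locally uniformly on $X_*$ as $t\to0$.
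\end{Lem}

\begin{proof}
The Li--Yau inequality gives
\begin{equation}\label{dtN}
\partial_tN(x,t)=-\int\Big(\Delta_y\log H+\frac m{2t}\Big)\dd\nu_{x,t}\leq0.
\end{equation}
As $t\to0$, the rescaled heat kernels converge to the Euclidean one, and \eqref{gauss} gives $N\to0$. As $t\to\infty$, we have $N\to-\ell$. In case (b) this is proved in \cite{Ni}. In case (a) we have $N(x,t)=N(x/\sqrt t,1)\to N(o,1)=-\ell$.
\end{proof}

\subsection{Comparison of two scales}

Fix $x\in X_*$ and write $\nu_t:=\nu_{x,t}$. Let $L^2_0(\nu_t)$ be the space of square integrable functions with mean zero. For $0<t<s$ we consider
\[
T_{s,t}:=P_{s-t}\colon L^2_0(\nu_s)\to L^2_0(\nu_t).
\]
Its adjoint is
\[
T_{s,t}^*\psi=\frac{P_{s-t}\big(\psi H(x,\cdot,t)\big)}{H(x,\cdot,s)}.
\]
Given $\phi\in L^2(\nu_s)$, we put
\[
u_t:=P_{s-t}\phi,\qquad V(t):=\Var_{\nu_t}(u_t),\qquad e(t):=\int|\nabla u_t|^2\dd\nu_t.
\]
By \eqref{gauss}, the function $u_t(z)$ is smooth on $X_*\times[0,s)$.

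\begin{Lem}\label{basic}
The following hold.
\begin{itemize}
\item[(i)] The function $e$ is non-decreasing, $V(t)=2\int_0^te(\tau)\dd\tau$, and $e(t)\leq V(s)/(2(s-t))$. In particular, $V(t)/t$ is non-decreasing and
\[
2t|\nabla u_0(x)|^2\leq V(t)\leq2te(t),\qquad \|T_{s,t}\|_{\rm op}^2\leq t/s.
\]
\item[(ii)] If $3t\leq s$, then $\|u_t\|_{L^4(\nu_t)}\leq\|u_{3t}\|_{L^2(\nu_{3t})}$.
\item[(iii)] If $t\leq s/2$ and $d(x,z)^2\leq s$, then
\[
|u_t(z)|+\sqrt s\,|\nabla u_t(z)|+s|\partial_tu_t(z)|\leq c(m,\theta)\|\phi\|_{L^2(\nu_s)}.
\]
\end{itemize}
\end{Lem}

\begin{proof}
For bounded $\phi$, (i) follows from the gradient estimate, from Lemma~\ref{duh} applied to $(P_t\phi)^2$, and from \eqref{poin}. The general case follows by approximation.

Part (ii) is hypercontractivity \cite{BBG}. We may assume that $\phi$ lies between two positive constants. Let $p(\tau):=1+3t/\tau$. Then
\[
\frac{\rm d}{{\rm d}\tau}\log\|u_\tau\|_{L^{p}(\nu_\tau)}
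=\frac{p'p^{-2}\Ent_{\nu_\tau}(u_\tau^p)+(p-1)\int u_\tau^{p-2}|\nabla u_\tau|^2\dd\nu_\tau}{\int u_\tau^p\dd\nu_\tau},
\]
which is non-negative by \eqref{lsi}. Part (iii) follows from \eqref{gauss} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Structure of harmonic functions of slow growth}

The whole section is devoted to the following statement.

\begin{Prop}\label{str}
There is a numerical constant $L>4$ with the following property. Suppose that Assumption~\ref{asu} holds with $\ell\leq L^{-5}$, and put $\kappa:=\log2/\log L$. Let $\Ha$ be the space of locally Lipschitz functions on $X$ which are harmonic on $X_*$ and are $O(d^{1+\kappa})$ at infinity. Then:
\begin{itemize}
\item[(i)] $\Var_{\nu_{x,t/L}}(u)\geq(2L)^{-1}\Var_{\nu_{x,t}}(u)$ for all $u\in\Ha$, $x\in X_*$ and $t>0$;
\item[(ii)] no non-constant $u\in\Ha$ has a critical point in $X_*$;
\item[(iii)] $\dim\Ha=m+1$.
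\end{itemize}
\end{Prop}

\subsection{Removing the dimension from the Bochner formula}\label{sB}

In this subsection $\ell$ need not be small. For $x\in X_*$, put $\zeta(y):=\nabla_x\log H(x,y,t)\in T_xX$, and define
\begin{gather*}
G(x,t):=2t\int\zeta\otimes\zeta\dd\nu_{x,t},\qquad D(x,t):=m-\tr G(x,t),\\
K(x,t):=\int\Big(\Big|\Hess_x\log H+\frac g{2t}\Big|^2+\Ric(\zeta,\zeta)\Big)\dd\nu_{x,t},\\
E_{x,t}(y):=\Hess_y\log H(x,y,t)+\frac g{2t},\qquad K^*(x,t):=\int|E_{x,t}|^2\dd\nu_{x,t}.
\end{gather*}
The quantities $D$, $K$ and $K^*$ vanish on $\R^m$. The next lemma bounds them by $\ell$ with no factor of $m$.

\begin{Lem}\label{def}
We have $D\geq0$ and $\Box N=-D/(2t)$. For $x\in X_*$ and $0<t'<t\leq s/2$, we have
\begin{gather}
\int_{t'}^tP_\tau\big[(s^2K+D)(\cdot,s-\tau)\big](x)\dd\tau\leq\frac{3s^2\ell}{t'},\label{defx}\\
\int_0^s\tau^2K^*(x,\tau)\dd\tau\leq2s\ell.\label{defy}
\end{gather}
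\end{Lem}

\begin{proof}
Fix $y\in X_*$, let all derivatives act on $x$, and put
\[
q(x,y,t):=t^2H\Big(\Delta\log H+\frac m{2t}\Big)\geq0.
\]
The Bochner formula gives $\Box(H\Delta\log H)=2H(|\Hess\log H|^2+\Ric(\zeta,\zeta))$. Completing the square, we find
\[
\Box q=2t^2k,\qquad k:=H\Big(\Big|\Hess\log H+\frac g{2t}\Big|^2+\Ric(\zeta,\zeta)\Big).
\]
Hence Lemma~\ref{duh} yields
\begin{equation}\label{super}
q(x,y,s)\geq\int_0^s2\sigma^2P_{s-\sigma}[k(\cdot,y,\sigma)](x)\dd\sigma.
\end{equation}

We first integrate in $y$. Since $\int\Delta_xH\dd y=0$, we have $\int q\dd y=tD/2$. Thus $D\geq0$, and
\begin{equation}\label{KD}
\int_0^s4\sigma^2P_{s-\sigma}[K(\cdot,\sigma)](x)\dd\sigma\leq sD(x,s).
\end{equation}
The identity $\Box(-H\log H)=H|\zeta|^2$ gives $\Box N=-D/(2t)$. Applying Lemma~\ref{duh} to $-N$, we get
\begin{equation}\label{Dl}
\int_0^sP_\tau[D(\cdot,s-\tau)](x)\dd\tau\leq2s\ell.
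\end{equation}
For $\tau_0\in(0,t')$, use \eqref{KD} at time $s-\tau_0$ and apply $P_{\tau_0}$. As $4(s-\tau)^2\geq s^2$ for $\tau\leq t$, this gives
\[
\int_{t'}^ts^2P_\tau[K(\cdot,s-\tau)](x)\dd\tau\leq sP_{\tau_0}[D(\cdot,s-\tau_0)](x).
\]
Averaging over $\tau_0$ and using \eqref{Dl} twice, we obtain \eqref{defx}.

We next integrate \eqref{super} in $x$. By the symmetry of $H$ and \eqref{dtN},
\[
2\int_0^{s'}\tau^2K^*(y,\tau)\dd\tau\leq-s'^2\,\partial_tN(y,s')\qquad(s'>0).
\]
By Lemma~\ref{nash}, there is $s'\in[s,2s]$ with $-\partial_tN(y,s')\leq\ell/s$. This proves \eqref{defy}.
\end{proof}

\begin{Lem}\label{hess}
If $|\phi|\leq R$, then on $X_*$ we have
\[
|\Hess P_t\phi|^2+\Ric(\nabla P_t\phi,\nabla P_t\phi)\leq CR^2\Big(K(\cdot,t)+\frac{1+D(\cdot,t)}{t^2}\Big).
\]
\end{Lem}

\begin{proof}
Fix $x$, and put $\nu:=\nu_{x,t}$ and $Z:=\sqrt{2t}\,\zeta$. For a bounded positive probability density $\rho$, the first inequality in \eqref{lsi} reads
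\[
\frac12\Big|\int\rho Z\dd\nu\Big|^2\leq\Ent_\nu(\rho).
\]
The Gibbs variational principle then gives
\begin{equation}\label{subg}
\int{\rm e}^{\langle v,Z\rangle}\dd\nu\leq{\rm e}^{|v|^2/2}\qquad(v\in T_xX).
\end{equation}
Since $\int Z\dd\nu=0$, it follows that $0\leq G\leq g$. Hence $|g-G|^2\leq D$.

Let $S\geq0$ be a symmetric tensor at $x$ with $|S|\leq1/2$, and put $Y_S:=\langle SZ,Z\rangle-\tr S$. Insert $v=S^{1/2}\gamma$ into \eqref{subg}, and average over a standard Gaussian vector $\gamma$. We get
\[
\int{\rm e}^{Y_S/2}\dd\nu\leq{\rm e}^{-\tr S/2}\det(I-S)^{-1/2}\leq{\rm e}^{|S|^2/2}.
\]
Thus the positive part of $Y_S$ has integral at most $1$. Moreover,
\[
\int Y_S\dd\nu=-\langle S,g-G\rangle\geq-\tfrac12\sqrt D.
\]
Therefore $\int|Y_S|\dd\nu\leq2+\frac12\sqrt D$. Splitting a general symmetric $S$ into its positive and negative parts, we obtain $\int|Y_S|\dd\nu\leq(8+2\sqrt D)|S|$.

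Now we have
\[
\Hess P_t\phi(x)=\int\phi\Big(\Hess_x\log H+\frac g{2t}\Big)\dd\nu+\frac1{2t}\int\phi\,(Z\otimes Z-g)\dd\nu.
\]
Pairing the last integral with $S$, we conclude that
\[
|\Hess P_t\phi|\leq R\big(\sqrt K+(4+\sqrt D)/t\big).
\]
Finally, $\nabla P_t\phi=\int\phi\,\zeta\dd\nu$ and $\Ric\geq0$ give $\Ric(\nabla P_t\phi,\nabla P_t\phi)\leq R^2K$.
\end{proof}

\subsection{Passing to smaller scales}

In the rest of this section we assume $\ell\leq L^{-5}$ and write $\eta:=L^{-1/4}$. We shall require finitely many times that $L$ exceeds a numerical constant. We fix $x\in X_*$ and use the notation of Lemma~\ref{basic}.

\begin{Def}
We say that $\phi\in L^2_0(\nu_s)$ is \emph{slow at scale $s$} if
\[
\|T_{s,s/L}\phi\|^2\geq\frac1{4L}\|\phi\|^2.
\]
\end{Def}

On $\R^m$, the ratio of these squared norms is $1/L$ for linear functions, and it is at most $1/L^2$ on their orthogonal complement. We show that a slow function behaves like a linear one at smaller scales.

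\begin{Prop}\label{down}
If $\phi$ is slow at scale $s$, then
\[
\frac{V(\tau)}\tau\geq(1-C\eta)\frac{V(s/L)}{s/L}\qquad\text{for all }\tau\in[s/L^3,s/L].
\]
\end{Prop}

\begin{proof}
We may assume $s=1$ and $V(1)=1$. Put $t:=L^{-1}$, $t':=L^{-4}$ and $R:=L^{1/4}$. By Lemma~\ref{basic}(ii), we have $\|u_{1/3}\|_{L^4(\nu_{1/3})}\leq1$. Write $u_{1/3}=\phi_1+\phi_2$, where $\phi_1$ is the truncation at $\pm R$. Then $\|\phi_2\|_{L^2(\nu_{1/3})}\leq1/R$. Define
\[
e_i(\tau):=\int|\nabla P_{1/3-\tau}\phi_i|^2\dd\nu_\tau\qquad(i=1,2).
\]
Lemma~\ref{basic}(i) gives $e_2(\tau)\leq3\eta^2$ for $\tau\leq1/6$.

The function $w_\tau:=P_{1/3-\tau}\phi_1$ has bounded gradient for $\tau\leq1/6$. Hence the Bochner formula and the equality case of Lemma~\ref{duh} give
\[
e_1(t)-e_1(t')=2\int_{t'}^t\!\int\big(|\Hess w_\tau|^2+\Ric(\nabla w_\tau,\nabla w_\tau)\big)\dd\nu_\tau\dd\tau.
\]
By Lemma~\ref{hess} and \eqref{defx}, this is at most $CR^2(t+\ell/t')\leq C\eta^2$. The triangle inequality now yields
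\[
\sqrt{e(t)}\leq\sqrt{e(t')}+\sqrt{e_1(t)-e_1(t')}+\sqrt{e_2(t)}+\sqrt{e_2(t')}\leq\sqrt{e(t')}+C\eta.
\]
Since $\phi$ is slow, we have $e(t)\geq V(t)/(2t)\geq1/8$. Thus $e(t')\geq(1-C\eta)e(t)$. For $\tau\in[L^{-3},L^{-1}]$, we conclude that
\[
V(\tau)\geq2(\tau-t')e(t')\geq(1-C\eta)\,2\tau e(t)\geq(1-C\eta)\,\tau V(t)/t.\qedhere
\]
\end{proof}

\begin{Cor}\label{crit}
Let $\phi\neq0$ be slow at scale $s$. Then
\begin{equation}\label{doub}
V(t/L)\geq\frac1{2L}V(t)\qquad\text{for all }0<t\leq s/L,
\end{equation}
and $\nabla P_s\phi(x)\neq0$. In particular, a linear space of functions which are slow at scale $s$ has dimension at most $m$.
\end{Cor}

\begin{proof}
For large $L$, Proposition~\ref{down} and the monotonicity of $V(t)/t$ give \eqref{doub} for $t\in[s/L^2,s/L]$. In particular, $u_{s/L}$ is slow at scale $s/L$, and \eqref{doub} follows by induction. Hence $V(sL^{-j})\geq c(2L)^{-j}$ for all $j$, with $c>0$.

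Suppose that $\nabla u_0(x)=0$. Since $u_0(x)=0$, we have $|u_t(z)|\leq c(d(x,z)^2+t)$ for $z$ in a fixed ball around $x$ and small $t$. The complement of this ball contributes $O(t^2)$ to $V(t)$, by \eqref{gauss} and Lemma~\ref{basic}(ii). Thus $V(t)=O(t^2)$, which contradicts the lower bound because $L>2$.

The last assertion holds because $\phi\mapsto\nabla P_s\phi(x)$ is injective on such a space.
\end{proof}

\subsection{Passing to larger scales}\label{sU}

We now show that slow functions can be carried to larger scales. Put $F:=-\log H(x,\cdot,\tau)$. The vector field $\nabla F$ transports the measures $\nu_\tau$, in the sense that $\partial_\tau H+\Div(H\nabla F)=0$. Its derivative $g/(2\tau)-E_{x,\tau}$ is close to that of a dilation by \eqref{defy}.

\begin{Prop}\label{up}
If $\phi\neq0$ is slow at scale $s$, then
\[
\phi':=T^*_{2s,\,s/(3L)}T_{s,\,s/(3L)}\phi
\]
is non-zero and slow at scale $2s$.
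\end{Prop}

\begin{proof}
We may assume $s=3L$ and $V(1)=1$. Put $\psi:=u_1$, so that $\phi'=T^*_{6L,1}\psi$. Proposition~\ref{down} gives $V(3)\leq3(1+C\eta)$. Therefore $\|\psi\|_{L^4(\nu_1)}\leq2$, and
\[
\|T^*_{3,1}\psi\|\geq\frac{\langle\psi,T_{3,1}u_3\rangle}{\|u_3\|}=V(3)^{-1/2}.
\]
Let $\tilde\psi$ be obtained by truncating $\psi$ at $\pm L^{1/4}$ and subtracting the mean. Then
\[
|\tilde\psi|\leq R:=2L^{1/4},\qquad\|\tilde\psi\|\leq1,\qquad\|\psi-\tilde\psi\|\leq4\eta.
\]
For $\tau>1$, define
\[
\xi:=T^*_{\tau,1}\tilde\psi,\qquad\chi(\tau):=\int\xi^2\dd\nu_\tau,\qquad J(\tau):=\int|\nabla\xi|^2\dd\nu_\tau.
\]
By Lemma~\ref{basic}(i), the function $\tau\chi(\tau)$ is non-increasing and at most $1$. The estimates above give $3\chi(3)\geq1-C\eta$. Where $\chi>0$, we put $U:=2\tau J/\chi$. We have $U\geq1$ by \eqref{poin}.

\begin{Clm}\label{freq}
We have $(\log(\tau\chi))'=(1-U)/\tau$, and for almost every $\tau$,
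\[
U'\leq\frac{4\tau}\chi\int|E_{x,\tau}|\,|\nabla\xi|^2\dd\nu_\tau.
\]
\end{Clm}

\begin{proof}
The function $\xi H$ solves the heat equation. It satisfies the upper bounds in \eqref{gauss} locally uniformly in $\tau>1$, and so $\chi$ and $J$ are $C^1$. Put $\mathcal L:=\Delta-\langle\nabla F,\nabla\cdot\rangle$. Then $\partial_\tau\xi=\mathcal L\xi-\langle\nabla F,\nabla\xi\rangle$. Integration by parts gives $\chi'=-2J$, which is the first assertion, and
\[
J'=-2\int\mathcal L\xi\,\big(\mathcal L\xi-\langle\nabla F,\nabla\xi\rangle\big)\dd\nu_\tau+\int|\nabla\xi|^2\Delta H\dd y.
\]
The vector field $W:=H\big(2\langle\nabla F,\nabla\xi\rangle\nabla\xi-|\nabla\xi|^2\nabla F\big)$ satisfies
\[
\Div W=2H\,\mathcal L\xi\,\langle\nabla F,\nabla\xi\rangle+2H\Hess F(\nabla\xi,\nabla\xi)+|\nabla\xi|^2\Delta H.
\]
This is integrable whenever $K^*(x,\tau)<\infty$, hence for almost every $\tau$. Using $\int\Div W=0$ and $\Hess F=g/(2\tau)-E_{x,\tau}$, we get
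\[
(\tau J)'=-2\tau\int(\mathcal L\xi)^2\dd\nu_\tau+2\tau\int E_{x,\tau}(\nabla\xi,\nabla\xi)\dd\nu_\tau.
\]
Since $U'=2(\tau J)'/\chi+4\tau J^2/\chi^2$ and $J^2\leq\chi\int(\mathcal L\xi)^2\dd\nu_\tau$, the claim follows.
\end{proof}

\begin{Clm}\label{L4}
We have $\int_2^{6L}\tau^2\int|\nabla\xi|^4\dd\nu_\tau\dd\tau\leq CR^4$.
\end{Clm}

\begin{proof}
For $y\in X_*$, consider the probability measure and the vectors
\[
\beta_y:=\frac{H(x,z,1)H(z,y,\tau-1)}{H(x,y,\tau)}\dd z,\qquad b(z):=\nabla_y\log H(z,y,\tau-1)\in T_yX.
\]
We have $\xi(y)=\int\tilde\psi\dd\beta_y$, and so $\nabla\xi(y)=\Cov_{\beta_y}(\tilde\psi,b)$. Hence
\[
|\nabla\xi(y)|^2\leq R^2\|\Cov_{\beta_y}(b,b)\|_{\rm op}.
\]
Differentiating the logarithm of $H(x,y,\tau)=\int H(x,z,1)H(z,y,\tau-1)\dd z$ twice in $y$, we get
\[
\Cov_{\beta_y}(b,b)=\frac g{2\tau(\tau-1)}+E_{x,\tau}(y)-\int E_{z,\tau-1}(y)\dd\beta_y(z).
\]
Note that ${\rm d}\beta_y(z)\dd\nu_\tau(y)={\rm d}\nu_{z,\tau-1}(y)\dd\nu_1(z)$. For $\tau\geq2$, it follows that
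\[
\int|\nabla\xi|^4\dd\nu_\tau\leq3R^4\Big(\tau^{-4}+K^*(x,\tau)+\int K^*(z,\tau-1)\dd\nu_1(z)\Big).
\]
We conclude by \eqref{defy}, since $\tau\leq2(\tau-1)$ and $L\ell\leq1$.
\end{proof}

We return to the proof of the proposition. Since $2\chi(2)\leq1$ and $3\chi(3)\geq1-C\eta$, Claim~\ref{freq} provides $\tau_0\in[2,3]$ with $U(\tau_0)\leq1+C\eta$. Let $\tau_1\leq6L$ be the largest number such that $\tau\chi\geq1/2$ on $[\tau_0,\tau_1]$. On this interval, the two claims, \eqref{defy} and the Cauchy--Schwarz inequality give
\[
U\leq U(\tau_0)+8(12L\ell)^{1/2}(CR^4)^{1/2}\leq1+C\eta.
\]
Therefore $\tau_1\chi(\tau_1)\geq(1-C\eta)(6L)^{-C\eta}$. For large $L$ this is at least $9/10$, because $\eta\log L\to0$. Hence $\tau_1=6L$.

Going back from $\tilde\psi$ to $\psi$, we obtain
\[
\sqrt{6L}\,\|\phi'\|\geq\sqrt{9/10}-4\eta\geq\sqrt{1/2}.
\]
Finally, $\phi'=T^*_{6L,6}\psi'$, where $\psi':=T^*_{6,1}\psi$ satisfies $\|\psi'\|^2\leq1/6$. Since $\|\phi'\|^2=\langle T_{6L,6}\phi',\psi'\rangle$, we get
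\[
\|T_{6L,6}\phi'\|^2\geq\frac{\|\phi'\|^4}{\|\psi'\|^2}\geq\frac1{2L}\|\phi'\|^2.\qedhere
\]
\end{proof}

We now fix a numerical $L$ which meets all the requirements made so far.

\begin{proof}[Proof of Proposition~\ref{str}]
Take a non-constant $u\in\Ha$ and $x\in X_*$. We have $P_tu=u$ by Lemma~\ref{duh}. The function $V(t):=\Var_{\nu_{x,t}}(u)$ is positive, and it is $O(t^{1+\kappa})$ as $t\to\infty$. Since $L^{1+\kappa}=2L$, the inequality $V(s)>4L\,V(s/L)$ cannot hold for all large $s$. Thus $u-u(x)$ is slow at arbitrarily large scales, and Corollary~\ref{crit} gives (i) and (ii). By (ii), we have $\dim\Ha\leq m+1$.

It remains to construct $m$ independent non-constant elements of $\Ha$. Fix $x\in X_*$. Choose an $m$-dimensional subspace of $C_c^\infty(X_*)$ on which $\phi\mapsto\nabla\phi(x)$ is injective. For $\phi$ in this subspace, \eqref{poin} and Lemma~\ref{basic}(i) give, as $s\to0$,
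\[
V(s)\leq(2+o(1))\,s|\nabla\phi(x)|^2,\qquad V(s/L)\geq(2-o(1))\,\frac sL|\nabla\phi(x)|^2.
\]
The errors are uniform on the subspace. After subtracting the means, we get an $m$-dimensional space of slow functions at some scale $s_0$. The map in Proposition~\ref{up} is linear and injective on such a space. Hence there is an $m$-dimensional space of slow functions at each scale $s_j:=2^js_0$.

For large $j$, choose a basis $\phi^j_1,\ldots,\phi^j_m$ of this space such that the functions $u^j_{k,t}:=P_{s_j-t}\phi^j_k$ are orthonormal in $L^2_0(\nu_1)$ at $t=1$. This is possible by \eqref{doub}, which also gives
\[
\|u^j_{k,s}\|^2_{L^2(\nu_s)}\leq2Ls^{1+\kappa}\qquad(1\leq s\leq s_j/L).
\]
By Lemma~\ref{basic}(iii), a subsequence converges locally uniformly on $X\times[0,\infty)$, and the limits $u_{k,t}$ satisfy
\[
|u_{k,t}(z)|+\sqrt s\,|\nabla u_{k,t}(z)|+s|\partial_tu_{k,t}(z)|\leq c\,s^{(1+\kappa)/2}
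\]
whenever $s\geq\max\{1,2t,d(x,z)^2\}$. Letting $s\to\infty$ and using $\kappa<1$, we find $\partial_tu_{k,t}=0$. Since the limits solve $\partial_tu+\Delta u=0$ on $X_*$, they belong to $\Ha$. By Lemma~\ref{basic}(ii), the functions $u^j_{k,1}$ are bounded in $L^4(\nu_1)$. Thus the limits are still orthonormal in $L^2_0(\nu_1)$, and (iii) follows.
\end{proof}

\section{Proof of the Main Theorem}

Let $(M,g_M)$ be closed with $\Ric\geq(n-1)g_M$, and let $X$ be the cone over $M$. Take orthogonal eigenfunctions $f_1,f_2,\ldots$ of $M$ for $\lambda_1,\lambda_2,\ldots$. Define $\alpha_k\geq1$ by
\[
\alpha_k(\alpha_k+n-1)=\lambda_k.
\]
Then $r^{\alpha_k}f_k$ is harmonic on $X_*$ and locally Lipschitz on $X$. The Main Theorem is the combination of the next two results.

\begin{Thm}\label{vol}
Suppose that $\log(\Vol(S^n)/\Vol(M))\leq L^{-5}$. Then for each $p\in M$ there is a unique $\rho(p)>0$ such that
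\[
\Psi(p):=\big(\rho(p)^{\alpha_1}f_1(p),\ldots,\rho(p)^{\alpha_{n+1}}f_{n+1}(p)\big)
\]
is a unit vector, and $\Psi\colon M\to S^n$ is a diffeomorphism.
\end{Thm}

\begin{proof}
For $u\in\Ha$, the coefficient $\int_Mu(r,\cdot)f_k$ solves an Euler equation in $r$ and is bounded near $r=0$. It is therefore a multiple of $r^{\alpha_k}$, and it vanishes if $\alpha_k>1+\kappa$. In the same way, $\int_Mu(r,\cdot)$ is constant. Thus $\Ha$ is spanned by $1$ and the functions $r^{\alpha_k}f_k$ with $\alpha_k\leq1+\kappa$. By Proposition~\ref{str}, these are the ones with $k\leq n+1$, and
\[
\mathbf u:=(r^{\alpha_1}f_1,\ldots,r^{\alpha_{n+1}}f_{n+1})\colon X_*\to\R^{n+1}
\]
is a local diffeomorphism.

In particular, $\partial_r\mathbf u\neq0$, and so $f_1,\ldots,f_{n+1}$ have no common zero. Along each ray, $|\mathbf u|$ increases from $0$ to $\infty$ with positive derivative. Hence $\mathbf u^{-1}(S^n)$ is the graph of a smooth function $\rho$ on $M$, and $\Psi$ is a local diffeomorphism. As $M$ is compact, $\Psi$ is a covering map. As $n\geq2$, it is a diffeomorphism.
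\end{proof}

\begin{Thm}\label{eig}
There is a numerical constant $C_0$ such that, if
\[
\epsilon_0:=\frac1{n+1}\sum_{k=1}^{n+1}\lambda_k-n\leq\frac1{C_0},
\]
then $\log(\Vol(S^n)/\Vol(M))\leq C_0\epsilon_0$.
\end{Thm}

\begin{proof}
Put $\epsilon:=\sum_{k=1}^m(\alpha_k-1)$. Since $\lambda_k-n=(\alpha_k-1)(\alpha_k+n)$, we have $\epsilon\leq\epsilon_0$. We may assume $\epsilon\leq1/2$.

Write $\mu_t:=\nu_{o,t}$. For $k\leq m$, let $u_k$ be a multiple of $r^{\alpha_k}f_k$, and consider the positive semi-definite matrices
\[
A_{jk}:=\langle\nabla u_j,\nabla u_k\rangle,\qquad Q_{jk}:=\langle\Hess u_j,\Hess u_k\rangle+\Ric(\nabla u_j,\nabla u_k).
\]
We normalize the $u_k$ so that $\int A\dd\mu_1=I$. By homogeneity,
\begin{equation}\label{trA}
\int\tr A\dd\mu_t=\sum_kt^{\alpha_k-1}.
\end{equation}
The Bochner formula reads $\Delta A=2Q$. Hence Lemma~\ref{duh} gives $P_\sigma A\geq A$ and
\begin{equation}\label{trQ}
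2\int\tr Q\dd\mu_t=\sum_k(\alpha_k-1)t^{\alpha_k-2}\leq\epsilon\qquad(t\geq1).
\end{equation}

The first claim says that $A$ is almost the identity. For a single eigenfunction, an estimate of this kind is in \cite{BF}. The gradient bound for $A^{1/2}$ in its proof is a form of the Araki--Yamagami inequality \cite{AY}.

\begin{Clm}\label{conc}
We have $|\nabla A|^2\leq4\|A\|_{\rm op}\tr Q$ and $\int|A^{1/2}-I|^2\dd\mu_1\leq4\epsilon$.
\end{Clm}

\begin{proof}
At a given point, apply a constant orthogonal matrix to $(u_k)$ so that $\nabla u_k=\sqrt{a_k}\,v_k$, where $(v_k)$ is an orthonormal basis. Then
\[
|\nabla A_{jk}|^2\leq(a_j+a_k)\big(|\Hess u_j(v_k,\cdot)|^2+|\Hess u_k(v_j,\cdot)|^2\big),
\]
which gives the first assertion.

For $h>0$, the derivative of $(A+hI)^{1/2}$ has the entries $\nabla A_{jk}/(\sqrt{a_j+h}+\sqrt{a_k+h})$. Its squared norm is thus at most $2\tr Q$. Apply \eqref{poin} to each entry, use \eqref{trQ}, and let $h\to0$. With $B:=A^{1/2}$ and $\bar B:=\int B\dd\mu_1$, we get $\int|B-\bar B|^2\dd\mu_1\leq2\epsilon$.

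Since $\bar B^2=I-\int(B-\bar B)^2\dd\mu_1$, we have $0\leq\bar B\leq I$ and $\tr\bar B\geq\tr\bar B^2\geq m-2\epsilon$. Therefore $\int|B-I|^2\dd\mu_1=2m-2\tr\bar B\leq4\epsilon$.
\end{proof}

Let $\mathsf n(z)$ be the number of eigenvalues of $A(z)$ smaller than $1/2$. Then $\mathsf n\leq12|A^{1/2}-I|^2$, and so $\int\mathsf n\dd\mu_1\leq48\epsilon$.

\begin{Clm}\label{CR}
We have $D(\cdot,\sigma)\leq2\tr(P_\sigma A-A)+\mathsf n$ on $X_*$ for all $\sigma>0$.
\end{Clm}

\begin{proof}
This is the Cram\'er--Rao inequality. Fix $z\in X_*$, and put $\bar A:=P_\sigma A(z)$, which is positive definite. For $a\in\R^m$, the function $u_a:=\sum a_ku_k$ satisfies
\[
\nabla u_a(z)=\int(u_a-u_a(z))\,\zeta\dd\nu_{z,\sigma}.
\]
By the Cauchy--Schwarz inequality and \eqref{poin},
\[
\langle\nabla u_a,v\rangle^2\leq\bar A(a,a)\,G(v,v)\qquad(v\in T_zX).
\]
Optimizing in $a$ and summing over an orthonormal basis of vectors $v$, we get $\tr G\geq\tr(\bar A^{-1}A)$.

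In an eigenbasis of $\bar A$, with eigenvalues $\bar a_k$, this says that $D\leq\sum_k(\bar a_k-A_{kk})/\bar a_k$. Every term lies in $[0,1]$. The terms with $\bar a_k\geq1/2$ add up to at most $2\tr(\bar A-A)$. There are at most $\mathsf n(z)$ other terms, because $\bar A\geq A(z)$.
\end{proof}

We now estimate $\ell=-N(o,1)$ in two steps. The functions $N$ and $D$ are invariant under the dilations $(z,t)\mapsto(\rho z,\rho^2t)$. For $0<\tau\leq1/2$, Claim~\ref{CR} and \eqref{trA} give
\[
\int D(\cdot,1-\tau)\dd\mu_\tau=\int D(\cdot,\tau^{-1}-1)\dd\mu_1\leq2\sum_k(\tau^{1-\alpha_k}-1)+48\epsilon\leq C\epsilon\,\tau^{-3/4}.
\]
By Lemma~\ref{duh}, the derivative of $\int N(\cdot,1-\tau)\dd\mu_\tau$ is the left-hand side divided by $2(1-\tau)$. Integrating over $(0,1/2)$ and dilating once more, we obtain
\begin{equation}\label{first}
\ell\leq C\epsilon-\int N(\cdot,1)\dd\mu_1.
\end{equation}

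For the second step, let $(\mathsf X_\tau)_{1\leq\tau\leq2}$ be a Brownian motion such that $\mathsf X_1$ has law $\mu_1$. Then $\mathsf X_\tau$ has law $\mu_\tau$. Let $\mathsf t$ be the first time at which $|A(\mathsf X_\tau)-I|\geq1/2$, with $\mathsf t:=2$ if there is none.

By Claim~\ref{conc}, the event $|A(\mathsf X_1)-I|\geq1/4$ has probability at most $C\epsilon$. By It\^o's formula, $A(\mathsf X_{\mathsf t})-A(\mathsf X_1)$ is the sum of a martingale term and $2\int_1^{\mathsf t}Q(\mathsf X_\tau)\dd\tau$. Before the time $\mathsf t$ we have $\|A\|_{\rm op}\leq3/2$. Hence Claim~\ref{conc} and \eqref{trQ} show that the first term has second moment at most $C\epsilon$, and that the norm of the second has mean at most $\epsilon$. Consequently,
\[
\mathbb P(\mathsf t<2)\leq C\epsilon.
\]
Before the time $\mathsf t$ we also have $\mathsf n(\mathsf X_\tau)=0$. Thus Claim~\ref{CR} and \eqref{trA} give
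\[
\E\big[1_{\{\tau<\mathsf t\}}D(\mathsf X_\tau,2-\tau)\big]\leq2\sum_k\big(2^{\alpha_k-1}-\tau^{\alpha_k-1}\big)\leq2\epsilon(2-\tau).
\]
Apply It\^o's formula to the bounded process $N(\mathsf X_\tau,2-\tau)$, which tends to $0$ as $\tau\to2$ by Lemma~\ref{nash}. With $N(\cdot,0):=0$, we get
\[
-\int N(\cdot,1)\dd\mu_1=-\E N(\mathsf X_{\mathsf t},2-\mathsf t)+\E\int_1^{\mathsf t}\frac{D(\mathsf X_\tau,2-\tau)}{2(2-\tau)}\dd\tau\leq C\epsilon\ell+\epsilon.
\]
Together with \eqref{first}, this gives $\ell\leq C\epsilon+C\epsilon\ell$. If $C\epsilon\leq1/2$, then $\ell\leq2C\epsilon$, and the theorem follows.
\end{proof}

Theorems~\ref{vol} and~\ref{eig} prove the Main Theorem. It remains to treat the non-compact case. The limit taken in the next proof concerns one fixed manifold, and so it has no effect on the constant.

\begin{proof}[Proof of Theorem~\ref{open}]
Let $X$ be as in Assumption~\ref{asu}(b), with $\ell\leq L^{-5}$. Fix $x\in X$ and put $\Ha_0:=\{u\in\Ha\colon u(x)=0\}$. By Proposition~\ref{str}, a basis of $\Ha_0$ defines a local diffeomorphism $\mathbf u\colon X\to\R^m$. It suffices to prove that $\mathbf u$ is proper, since it is then a covering map.

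Suppose that $\mathbf u(z_j)$ is bounded while $R_j:=d(x,z_j)\to\infty$. For every $u\in\Ha_0$, Proposition~\ref{str}(ii) and Lemma~\ref{basic}(i) give
\[
|u(z_j)|\leq c|\nabla u(x)|\leq cR_j^{-1}\|u\|_{L^2(\nu_{x,R_j^2})}.
\]
Choose a basis $u^j_1,\ldots,u^j_m$ of $\Ha_0$ which is orthonormal in $L^2(\nu_{x,R_j^2})$. Then $u^j_k(z_j)\to0$. On the rescaled manifolds $X_j:=(X,R_j^{-2}g)$, these functions are uniformly $O((1+d)^{1+\kappa})$ and uniformly locally Lipschitz, by Proposition~\ref{str}(i) and Lemma~\ref{basic}(iii).

A subsequence of $(X_j,x)$ converges to a metric cone $(Y,o)$ \cite{CC0}. The volume measures and the heat kernels converge as well \cite{AHT,CC1,Di}. We may assume that $z_j\to z$, where $r(z)=1$, and that $u^j_k\to v_k$ locally uniformly. The functions $v_k$ are harmonic, are orthonormal in $L^2(\nu_{o,1})$, and vanish at $o$ and at $z$. Every element of their span $\Ha'$ satisfies the inequality in Proposition~\ref{str}(i) at all points and scales.

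We need the following property of $Y$.
\begin{itemize}
\item[$(*)$] For $y\in Y$ and $s>0$, a subspace of $L_0^2(\nu_{y,s})$ on which $\|T_{s,s/L}\phi\|^2\geq(2L)^{-1}\|\phi\|^2$ has dimension at most $m$.
\end{itemize}
Indeed, suppose that such a subspace has dimension $m+1$. Approximate a basis by continuous functions with compact support, transplant them to $X_j$, and subtract the means. For large $j$ we get an $(m+1)$-dimensional space of slow functions, which contradicts Corollary~\ref{crit}.

By separation of variables \cite{Di}, a harmonic function on $Y$ which vanishes at $o$ and is $O(r^{1+\kappa})$ is a finite sum of homogeneous ones, with degrees in $(0,1+\kappa]$. Functions of different degrees are orthogonal in every $L^2(\nu_{o,t})$, and $L^{1+\kappa}=2L$. Hence $(*)$ at $o$ shows that the space of these harmonic functions has dimension at most $m$. So this space is $\Ha'$, and $\Ha'$ is invariant under $r\partial_r$.

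For $v\in\Ha'$ and $t>0$, we deduce that
\[
\Cov_{\nu_{z,t}}(v,r^2)=2\int_0^tP_\tau\langle\nabla v,\nabla r^2\rangle(z)\dd\tau=4t\,(r\partial_rv)(z)=0.
\]
Moreover, $P_tr^2=r^2+2mt$, and so $\Var_{\nu_{z,t}}(r^2)=8t+8mt^2$. For $s:=1/m$, this gives
\[
\Var_{\nu_{z,s/L}}(r^2)\geq\frac1{2L}\Var_{\nu_{z,s}}(r^2).
\]
Thus $\Ha'$ and $r^2-P_sr^2(z)$ span a space of dimension $m+1$ which violates $(*)$ at $z$. This contradiction shows that $\mathbf u$ is proper.
\end{proof}

\end{document}
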